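# Von Neumann entropy of all-to-all random quantum circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider all-to-all random quantum circuits of fixed depth and fixed local dimension, with arbitrary single-site noise and measurements. We prove that, as the number of qudits diverges, the von Neumann entropy per qudit converges to the minimum of a Bethe entropy over the fixed points of a recursion on quantum messages. This determines the Page curve, the coherent information and the purification entropy of Haar random qubit circuits. The result follows from a general formula for quantum sources joined by channels along a random regular graph, which requires no symmetry or convexity assumption. The main ingredient is a proof of replica symmetry for quantum side information, based on strong subadditivity and modular theory.

## I. Introduction

Random circuits are the standard model for the spreading and the loss of information in many-body quantum systems [1]. Their basic observables are von Neumann entropies: the entanglement of a subsystem, the coherent information of a noisy evolution, and the entropy that survives repeated measurements. For generic gates, these are usually computed after one of two simplifications. The first sends the local dimension to infinity, and the entropy becomes a minimal cut [2]. The second replaces it by an annealed Rényi entropy [3], [4]. Recovering the von Neumann entropy from Rényi entropies requires an uncontrolled replica limit.

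The natural mean-field setting is the *all-to-all* circuit, in which gates act on uniformly random pairs of qudits [5], [6]. Nahum, Roy, Skinner and Ruhman [6] characterize the phases of its monitored version by a limiting entropy per qubit. They analyze this quantity in the minimal-cut approximation, and use the locally tree-like geometry to predict the critical point for postselected measurements. Related trees are studied in [7], with Born-rule measurements, and in [8], with a replica cavity method. The recursions of [6], [7] follow the state of one qubit at the root of a tree, and do not give the extensive entropy of the circuit. To our knowledge, for Haar gates at finite local dimension, neither the existence of this entropy density at general depth nor a formula for it was known.

We prove both (Theorem 2 and Corollary 1). They follow from a formula for general sparse quantum networks (Theorem 1), which is a quantum counterpart of the cavity formulas of sparse Bayesian inference [9]. Its order parameter is the joint state of one wire and of everything the observer holds. Messages of this kind appear in belief propagation for classical-quantum channels [10], [11].

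The proof replaces wires by independent side channels. The resulting sum rule is controlled by averaging over a small perturbation, as in the interpolation method for Bayesian inference [12]. The perturbation reveals a few wires, in the spirit of the pinning lemmas of [9], [13], [14]. We select the correct fixed point by spatial coupling, a proof technique from [15], [16], together with the potential argument of [17].

The main new step is to show that two random wires behave as if they came from independent copies of the network. Pinning only produces an approximate quantum Markov chain. Exact chains have a product structure [18], but approximate ones can be far from exact ones [19]. We get around this with an ultraproduct, using the description of quantum experiments by cocycle moments due to Guţă and Jenčová [20]. A classical correlation between the two wires remains. We remove it by showing that postselection cannot change the entropy density, with the polynomial method of [21], [22].

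Section II contains the model and the results. Section III proves the general formula and Section IV applies it to circuits. The operator-algebraic and concentration arguments are in the appendices.

## II. Asymptotic entropy of sparse quantum networks

All physical systems are finite-dimensional. We write $S$ for the von Neumann entropy, $S(X|Y)=S(XY)-S(Y)$, and $I(X:Y|Z)$ for the conditional mutual information.

Let $\mathcal A$ be a finite set of *types* with an involution $a\mapsto\bar a$ that has no fixed point. Let $\mathcal A_+$ contain one type from each pair. Fix Hilbert spaces $H_a$, an integer $r\ge1$, and the following data.

- **(H1)** A *source* is a random state $\xi$ on $O\otimes\bigotimes_a H_a^{\otimes r}$. The factors $H_a$ are its *legs*. Every leg of type $a$ has the same non-random marginal $\theta_a$.
- **(H2)** For $a\in\mathcal A_+$, $\mathsf N_a$ is a channel from $H_a\otimes H_{\bar a}$ to a system $X$. The same channel with its inputs exchanged is denoted $\mathsf N_{\bar a}$.

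Take $n$ independent sources. Independently for each $a\in\mathcal A_+$, match the $rn$ legs of type $a$ uniformly at random with those of type $\bar a$, and apply $\mathsf N_a$ to each pair. The observer holds all the systems $O$ and all the channel outputs. Let $S_n$ be the entropy of the observer's state, for given sources and matchings.

### A. Main results

A *message* of type $a$ is a state $\mu$ on $H_a\otimes A$ with marginal $\theta_a$, where the *side system* $A$ is arbitrary. Convex combinations of messages are formed on the direct sum of the side systems, so that they carry a classical flag. We denote by $\bot$ the message with trivial side system, and by $\top$ a purification of $\theta_a$.

For messages $\mu,\nu$ of types $a,\bar a$ with side systems $A,A'$, apply $\mathsf N_a$ to the two legs of $\mu\otimes\nu$ and set
$$B_a(\mu,\nu)=S(X|AA').$$
We identify $\mu$ with the bounded function $B_a(\mu,\cdot)$, and let $\mathcal K_a$ be the closure of these functions in the supremum norm. The elements of $\mathcal K=\prod_a\mathcal K_a$, normed by the sum of the norms, are called *profiles*. Put
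$$B(\mu,\nu)=r\sum_{a\in\mathcal A}B_a(\mu_a,\nu_{\bar a}).$$

Now take one source $\xi$, and for each leg $j$ an independent message of the conjugate type with side system $A_j$. Joining leg $j$ to its message through the channel gives an output $X_j$. If all legs are joined, set
$$V_\xi=S\big(O\,(X_j)_j\,\big|\,(A_j)_j\big).$$
If all legs except $j$ are joined, we obtain a new message $T_{\xi,j}$. It is the state of leg $j$ together with the side system $O\,(X_lA_l)_{l\ne j}$.

Given a profile $\mu$, use the message $\mu_{\bar a}$ on every leg of type $a$. Let $V(\mu)=\mathbb E V_\xi$, and let $T(\mu)_a$ be the average of $T_{\xi,j}$ over $\xi$ and over the $r$ legs of type $a$. By Lemma 1 below, $\mathcal K$ is compact and these definitions extend continuously to it. The *Bethe entropy* is
$$\Phi(\mu)=V(\mu)-\tfrac12B(\mu,\mu).$$

**Theorem 1 (Entropy of a sparse quantum network).** *Under (H1) and (H2),*
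$$\frac{S_n}{n}\longrightarrow s:=\min\{\Phi(\mu):\ \mu\in\mathcal K,\ T(\mu)=\mu\}\qquad\text{in }L^1.\tag{1}$$
*The minimum is unchanged if $\mathcal K$ is replaced by any closed convex $T$-invariant subset containing $\bot$ and $\top$.*

We turn to circuits on $N=2n$ qudits of dimension $q$. Each qudit starts in a state $\zeta$ on $\mathbb C^q\otimes R$, where $R$ is its own reference system. Layer $\ell\in\{1,\dots,d\}$ pairs the qudits uniformly at random, applies an independent copy of a random gate $U_\ell$ to each pair, and then applies a channel $\mathsf E_\ell:\mathbb C^q\to\mathbb C^q\otimes Y_\ell$ to each qudit. We assume that the law of $U_\ell$ is invariant under right multiplication by tensor products of generalized Pauli operators. Haar gates satisfy this. Let $S_N^{\rm circ}$ be the joint entropy of all the systems $R$ and $Y_\ell$.

The associated network has $r=2$. Its source is the tensor product of $\zeta^{\otimes2}$ and the Choi states of the channels $\mathsf E_\ell^{\otimes2}(U_\ell\cdot U_\ell^*)$, with the output qudits of layer $d$ traced out. The system $O$ consists of all its factors $R$ and $Y_\ell$. Type $a_\ell$ is carried by the two qudits leaving layer $\ell-1$ (by those of $\zeta^{\otimes 2}$ if $\ell=1$). Type $\bar a_\ell$ is carried by the two Choi inputs of layer $\ell$. Every $\mathsf N_a$ is the Bell measurement.

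**Theorem 2 (Entropy of an all-to-all circuit).** *Let $s$ be given by (1) for this network. Then $S_N^{\rm circ}/N\to s/2-2d\log q$ in $L^1$.*

The model of [6] runs in continuous time. Haar gates act on uniform pairs of qubits at total rate $(1-p)N$, and Born-rule measurements in the computational basis act on uniform qubits at total rate $pN$. Start from the maximally mixed state, and let $\Sigma_N(t)$ be the expected entropy of the state at time $t$ given the outcomes.

**Corollary 1 (Purification entropy).** *For all $p\in[0,1]$ and $t\ge 0$, the limit $\Sigma(t)=\lim_N\Sigma_N(t)/N$ exists, and so does $\lim_{t\to\infty}\Sigma(t)$. Moreover $\Sigma(t)=\frac12(s_d-s_d')+O_t(1/d)$. Here $s_d$ and $s_d'$ are the values (1), with and without the reference, for the $d$-layer discretization defined in Section IV.*

### B. Examples

*Page curve.* Let $\zeta$ be a pure qudit and $\mathsf E_\ell$ the identity for $\ell<d$. Let $\mathsf E_d$ move the qudit to $Y_d$ with probability $f$, and write an erasure flag otherwise. Then $S_N^{\rm circ}-Nh(f)$, with $h$ the binary entropy, is the mean entanglement entropy of a random subsystem of density $f$.

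*Coherent information.* Let $\zeta$ be maximally entangled, let the $\mathsf E_\ell$ be arbitrary noise channels, and move all qudits to $Y_d$ at the end. The coherent information is the entropy without $R$ minus the entropy with $R$. Theorem 2 gives both.

*Competing fixed points.* Take $\mathcal A=\{a,\bar a\}$, $r\geq2$, a GHZ source on $2r$ qubits, trivial $O$, and Bell measurements. Let $z$ be the message that holds a classical copy of the leg in the computational basis. The outgoing message is $\bot$ if all incoming ones are $\bot$, it is $\top$ if all are $\top$, and it is $z$ otherwise. The triangle spanned by $\bot,z,\top$ is therefore invariant, and its fixed points are its vertices. Their Bethe entropies are $2r$, $r+1$ and $2r$ bits, so $s=r+1$ bits. This agrees with a stabilizer count, which gives $(r+1)n-2$ bits on a connected graph. Here both extreme fixed points give the wrong value.

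In general (1) is an infinite-dimensional problem, and we do not claim an efficient way of solving it. By Lemma 2, $\Phi(T^k\bot)$ and $\Phi(T^k\top)$ are nonincreasing sequences of explicit upper bounds on $s$.

### C. Key ideas in the proofs

We use two interpolations. The first turns $L$ independent copies of the network into a ring, in which edges join copies at distance at most $W$. By replica symmetry (Proposition 1), the entropy added by an edge depends only on the average messages at its two ends. These are the same at all positions of the ring, so the entropy density does not change.

The second interpolation opens the ring and gradually replaces its edges by messages from a profile $P$. It ends with independent sources and produces $\Phi(P)$, up to a remainder that is quadratic in the difference between $P$ and the true messages. The true messages lie between two recursions, started from $\bot$ and from $\top$. For a suitable minimizer $P$, the boundary condition propagates through the whole chain and the remainder vanishes as $W\to\infty$.

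## III. Proof of the variational formula

The constants $C$ in this section depend only on the data (H1)–(H2). The following lemma is proved in Appendix B.

**Lemma 1 (Properties of messages).** *The set $\mathcal K$ is compact and convex. The maps $B_a$, $V_\xi$ and $T_{\xi,j}$ are affine and Lipschitz in each message. There is a partial order $\preceq$, defined by a closed convex cone, with the following properties.*

1. *Applying a channel to the side system lowers a message. We have $\bot\preceq\mu\preceq\top$ on $\mathcal K$, and $T$ is increasing.*
2. *The norm is additive on the cone. In particular, monotone sequences in $\mathcal K$ converge.*
3. *$B_a$ extends bilinearly. For $x,y\in\mathcal K-\mathcal K$ we have $|B_a(x_a,y_{\bar a})|\le2\|x\|$, and $B_a(x_a,y_{\bar a})\le0$ if $x,y\succeq0$.*
4. *For $\mu,\mu+x\in\mathcal K$, $\;V(\mu+x)-V(\mu)=\int_0^1B(T(\mu+vx),x)\,dv$.*

### A. Interpolating networks

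Put $n$ independent sources at each position $i\in\{1,\dots,L\}$. The $rn$ legs of type $a$ at position $i$ form the *class* $(i,a)$. We use three kinds of operations.

- An *edge* applies $\mathsf N_a$ to legs from two prescribed classes $(i,a)$ and $(i',\bar a)$.
- A *probe* joins a leg of class $(i,a)$ to a fresh copy of a fixed message $\nu$. It outputs $X$ and the side system of $\nu$.
- A *pin* outputs its leg unchanged.

A *load* $m$ is a multiset of edges and probes. The network $(m,u)$ consists of $m$ and of $\lfloor un\rfloor$ pins in each class, placed uniformly at random on distinct legs. The remaining legs are *free* and are not observed. Let $F(m,u)$ be the expected entropy of the observed system, minus the entropies of the side systems of the probes. Adding one operation changes $F$ by a conditional entropy of $X$ or of a leg, hence by at most $C$.

A free leg, with the whole observed system as side system, is a message. Let $Q_{i,a}=Q_{i,a}(m,u)\in\mathcal K_a$ be its average over the network and over the free legs of class $(i,a)$.

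**Proposition 1 (Replica symmetry).** *Fix $L$, $\epsilon\in(0,1/4)$, a finite list of probe messages and a load $\alpha$. Put $\beta_e=B_a(Q_{i,a},Q_{i',\bar a})$ for an edge $e$, and $\beta_e=B_a(Q_{i,a},\nu)$ for a probe. Then*
$$\frac1\epsilon\int_0^\epsilon\Big|F(m+\alpha,u)-F(m,u)-\sum_{e\in\alpha}\beta_e\Big|\,du\longrightarrow0\qquad(n\to\infty),$$
*uniformly over the loads $m$ that use at most $(r-2\epsilon)n$ legs of each class.*

The proof is in Appendix D.

### B. The sum rule

Fix $P\in\mathcal K$, $W\geq1$ and $L>2W$. Let $w_j=\mathbf 1_{|j|\le W}/(2W+1)$ and $T_t(\mu)=T((1-t)\mu+tP)$. Consider the recursion
$$\mu_i^{k+1}=T_t\Big(\sum_jw_j\mu^k_{i+j}\Big)\quad(1\le i\le L),\qquad\mu_i^k=P\quad\text{otherwise}.\tag{2}$$
Let $\mu_i^{k,-}$ and $\mu_i^{k,+}$ be its solutions started from $\bot$ and from $\top$. Define
$$\Gamma_k(t)=\max_i\|\mu_i^{k,-}-P\|+\max_{i,i'}\big|B(\mu_i^{k,+}-\mu_i^{k,-},\,\mu_{i'}^{k,+}-\mu_{i'}^{k,-})\big|.$$

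**Proposition 2 (Sum rule).** *For all $P,W,L$ and $k$,*
$$\limsup_{n\to\infty}\Big|\frac{\mathbb ES_n}{n}-\Phi(P)\Big|\le C\Big(\frac WL+\int_0^1\Gamma_k(t)\,dt\Big).$$

*Proof.* Fix $\epsilon$ and finite-dimensional messages $P^\epsilon$ with $\|P^\epsilon-P\|\le\epsilon$. All probes use these messages. Define four loads, indexed by $1\le i\le L$, $|j|\le W$ and $a\in\mathcal A_+$:

- $\alpha_0$ has, for each $(i,j,a)$, an edge from $(i,a)$ to $(i,\bar a)$;
- $\alpha_1$ has instead an edge from $(i,a)$ to $(i+j\bmod L,\bar a)$;
- $\alpha_2$ is $\alpha_1$ with each edge such that $i+j\notin[1,L]$ replaced by probes on its two legs;
- $\alpha_3$ is $\alpha_1$ with every edge so replaced.

Each uses $2W+1$ legs per class. Let $J=\lfloor(r-2\epsilon)n/(2W+1)\rfloor$, and let $F_b$ be the average of $F(J\alpha_b,u)$ over $u\in(0,\epsilon)$. Since one operation changes $F$ by at most $C$,
$$F_0=L\,\mathbb ES_n+O(\epsilon Ln),\qquad F_2-F_1=O(Wn),\qquad F_3=Ln\,V(P)+O(\epsilon Ln).\tag{3}$$

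*From $\alpha_0$ to $\alpha_1$.* Replace the $J$ copies of $\alpha_0$ one at a time. At step $g\in\{0,\dots,J-1\}$ we compare $m+\alpha_0$ with $m+\alpha_1$, where $m=g\alpha_1+(J-1-g)\alpha_0$. This load is invariant under cyclic shifts, so $Q_{i,a}$ does not depend on $i$. The sums $\sum_e\beta_e$ for $\alpha_0$ and $\alpha_1$ are therefore equal. Proposition 1 gives
$$F_1-F_0=o(n).\tag{4}$$

*From $\alpha_2$ to $\alpha_3$.* Now take $m=g\alpha_3+(J-1-g)\alpha_2$. Replacing an edge by two probes changes $\sum_e\beta_e$ by
$$B_a(P_a,P_{\bar a})-B_a(Q_{i,a}-P_a,\,Q_{i',\bar a}-P_{\bar a})+O(\epsilon).\tag{5}$$
The first terms, summed over all edges and steps, give $Ln\,[\frac12B(P,P)+O(\epsilon+W/L)]$.

We bound the second term. Let $t=g/J$, choose a uniform free leg of class $(i,a)$, and explore the network from its source to depth $k$. Up to errors $O(\epsilon)+o(1)$, a new leg at position $i'$ is joined to a new source at position $i'+j\in[1,L]$ with probability $(1-t)w_j$, and it carries a probe otherwise. The exploration can thus be coupled with the corresponding branching process, with failure probability $O_k(\epsilon)+o(1)$.

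Suppose the coupling succeeds. Keep only the observed systems attached to sources of depth less than $k$. This lowers the message to that of the tree with $\bot$ at depth $k$. Conversely, give the observer a purification of the connecting leg of each source at depth $k$. From these purifications the observer can prepare the rest of those sources, and then the rest of the network. So the message is below that of the tree with $\top$ at depth $k$.

The maps $T_{\xi,j}$ are multi-affine, so the averages of the tree messages obey (2), up to an error $O_k(\epsilon)$ due to $P^\epsilon$. When the coupling fails we use the bounds $\bot$ and $\top$. We obtain profiles with
$$\underline\mu_i\preceq Q_i\preceq\overline\mu_i,\qquad\|\underline\mu_i-\mu_i^{k,-}\|+\|\overline\mu_i-\mu_i^{k,+}\|=O_k(\epsilon)+o(1).$$
Write $Q_i-P=(Q_i-\underline\mu_i)+(\underline\mu_i-P)$. By Lemma 1(3), the second term of (5) has absolute value at most
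$$|B(\overline\mu_i-\underline\mu_i,\overline\mu_{i'}-\underline\mu_{i'})|+2\|\underline\mu_i-P\|+2\|\underline\mu_{i'}-P\|\le4\Gamma_k(t)+O_k(\epsilon)+o(1).$$
The function $\Gamma_k$ is continuous. Summing over the steps with Proposition 1 gives
$$\Big|\frac{F_3-F_2}{Ln}-\frac12B(P,P)\Big|\le C\Big(\frac WL+\int_0^1\Gamma_k\Big)+O_k(\epsilon)+o(1).$$
Combine this with (3) and (4), then let $n\to\infty$ and $\epsilon\to0$. ∎

### C. Vanishing of the remainder

Let $\mathcal K'\subseteq\mathcal K$ be closed, convex and $T$-invariant, and let it contain $\bot$ and $\top$.

**Lemma 2 (Descent).** *If $\mu\in\mathcal K'$ is comparable with $T\mu$, then $T^k\mu$ converges monotonically to a fixed point $T^\infty\mu\in\mathcal K'$, and $\Phi(T^k\mu)$ is nonincreasing.*

*Proof.* Convergence follows from Lemma 1(1)–(2). Put $x=T\mu-\mu$. The difference $T(\mu+vx)-T\mu$ has the same sign as $x$, so Lemma 1(3)–(4) gives $V(T\mu)-V(\mu)\le B(T\mu,x)$. Hence $\Phi(T\mu)-\Phi(\mu)\le\frac12B(x,x)\le0$. ∎

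The fixed points in $\mathcal K'$ therefore form a nonempty compact set. Among those that minimize $\Phi$, choose $P$ with $\|P-\bot\|$ minimal. By Lemma 1(2), no other minimizer lies below $P$.

**Proposition 3.** *For this $P$ and every $t\in(0,1)$, $\;\lim_{W\to\infty}\sup_{L}\lim_{k\to\infty}\Gamma_k(t)=0$.*

*Proof.* Run (2) on the half-line $i\ge1$, with $\mu_i=P$ for $i\le0$, starting from $\bot$. By induction, the iterates increase with $k$, decrease with $i$ and stay below $P$. Let $\mu_i$ be their limit, and let $\lambda^-_W=\lim_{i\to\infty}\mu_i$. This is a fixed point of $T_t$ in $\mathcal K'$. Starting from $\top$ reverses all the orders and gives a fixed point $\lambda_W^+\succeq P$. Comparison with the finite chain gives
$$\lambda_W^-\preceq\lim_k\mu_i^{k,-}\preceq P\preceq\lim_k\mu_i^{k,+}\preceq\lambda_W^+.$$
By Lemma 1(2)–(3), it is enough to prove that
$$\lambda_W^-\to P,\qquad B(\lambda_W^+-P,\lambda_W^+-P)\to0.\tag{6}$$

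Put $V_t(\mu)=V((1-t)\mu+tP)/(1-t)$ and $\Phi_t=V_t-\frac12B(\cdot,\cdot)$. Lemma 1(4) holds for the pair $V_t,T_t$. Write
$$\lambda=\lambda_W^-,\qquad\nu_i=\sum_jw_j\mu_{i+j},\qquad\delta_j=\mu_j-\mu_{j+1},\qquad\Delta=\sum_j\delta_j=P-\lambda.$$
We have $T_t\nu_i\preceq\mu_i$ for all $i\in\mathbb Z$. On the segment from $\nu_{i+1}$ to $\nu_i$, the value of $T_t$ is thus below $\mu_i$, and
$$V_t(\nu_i)-V_t(\nu_{i+1})\ge B(\mu_i,\nu_i-\nu_{i+1}).$$
Sum over $i$, using $\mu_i=\lambda+\sum_{j\ge i}\delta_j$ and $\nu_i-\nu_{i+1}=\sum_lw_{i-l}\delta_l$. The sums converge absolutely by Lemma 1(2)–(3). With $c_j=\sum_{i\le j}w_i$, which satisfies $c_j+c_{-j}=1+w_j$, we get
$$\begin{aligned}V_t(P)-V_t(\lambda)&\ge B(\lambda,\Delta)+\sum_{j,l}c_{j-l}B(\delta_j,\delta_l)\\&=B(\lambda,\Delta)+\tfrac12B(\Delta,\Delta)+\tfrac12\sum_{j,l}w_{j-l}B(\delta_j,\delta_l).\end{aligned}$$
Every $B(\delta_j,\delta_l)$ is nonpositive, so the last sum is at least $B(\Delta,\Delta)/(2W+1)$. Therefore
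$$\Phi_t(\lambda)\le\Phi_t(P)+C/W.\tag{7}$$
Lemma 1(3) is unchanged when both signs are reversed, so (7) also holds for $\lambda_W^+$.

Now let $\lambda$ be a limit point of $\lambda_W^-$ or of $\lambda_W^+$, and put $\mu=(1-t)\lambda+tP$. Expanding the quadratic form in (7) gives
$$0\ge(1-t)\big(\Phi_t(\lambda)-\Phi_t(P)\big)=\big[\Phi(\mu)-\Phi(P)\big]+\frac{t(1-t)}2\,\big|B(\lambda-P,\lambda-P)\big|.$$
The profile $T\mu=\lambda$ is comparable with $\mu$. By Lemma 2, $\Phi(\mu)\ge\Phi(T^\infty\mu)\ge\Phi(P)$. Hence $B(\lambda-P,\lambda-P)=0$, and $T^\infty\mu$ is a minimizer. In the lower case $T^\infty\mu\preceq\lambda\preceq P$, and the choice of $P$ forces $\lambda=P$. This proves (6). ∎

*Proof of Theorem 1.* Apply Proposition 2 with this $P$ and with $L=W^2$. Let $k\to\infty$ and then $W\to\infty$. By Proposition 3 and dominated convergence, $\mathbb ES_n/n\to\Phi(P)$. This holds for every admissible $\mathcal K'$. Convergence in $L^1$ follows from Lemma 5 in Appendix C, with $p$ the identity. ∎

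## IV. Derivation of the circuit formulas

*Proof of Theorem 2.* The Choi inputs are maximally mixed, and the outputs of layer $\ell$ have marginal $\operatorname{tr}_{Y_\ell}\mathsf E_\ell(\mathbb 1/q)$. So (H1) holds.

By teleportation, the $Nd$ Bell outcomes are independent and uniform on $q^2$ values. Given these outcomes, the systems $O$ are in the state produced by the circuit with one Pauli operator inserted on each gate input. The insertions do not change the law of the gates. Thus
$$\mathbb ES_n=\mathbb ES_N^{\rm circ}+2Nd\log q.$$
Resampling a gate or exchanging two wires affects only the observed systems in a forward light cone of bounded size. The bounded differences inequality gives $\operatorname{Var}S_N^{\rm circ}=O(N)$, and Theorem 1 concludes. ∎

*Proof of Corollary 1.* Let $\zeta$ be maximally entangled. Given the outcomes, the qubits and their references are in a pure state. So $\Sigma_N(t)=\mathbb E\,S(R^N|\text{record})$, which is nonnegative and nonincreasing in $t$.

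In the $d$-layer discretization, each gate is Haar with probability $2(1-p)t/d$, and is a uniform product of Pauli operators otherwise. Each qubit is then measured with probability $pt/d$, and $Y_\ell$ records the decision and the outcome. The Pauli operators commute with the measurements up to relabeling of the outcomes, and are absorbed by the next Haar gate, so they can be omitted. By Theorem 2, $\mathbb E\,S(R^N|\text{record})/N\to\frac12(s_d-s_d')$ in this model.

Compare one layer with a time slot of length $t/d$. In both models, delete every event that shares a qubit with another event of the slot. This deletes $O_t(N/d^2)$ events on average. Given their numbers, the remaining gates and measurements are placed uniformly on disjoint qubits. The two slots can therefore be coupled so that they differ in $O_t(N/d^2+\sqrt N)$ events on average.

Exchange the slots one at a time. An exchange affects only the outcomes in the forward light cones of these events. Later slots are independent, and a light cone grows at a bounded rate, so each cone contains $O_t(1)$ outcomes on average. Summing over the slots,
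$$\limsup_N\big|\Sigma_N(t)/N-\tfrac12(s_d-s_d')\big|=O_t(1/d).$$
Since $d$ is arbitrary, $\Sigma(t)$ exists. It is nonincreasing and nonnegative, so it converges as $t\to\infty$. ∎

## Appendix A. Auxiliary lemmas

We use the fact that $S(X|Y)$ is uniformly continuous in trace norm, with a modulus that depends only on $\dim X$ [23].

For faithful normal states $\psi,\chi$ on a von Neumann algebra $\mathcal M$, let $\sigma^\chi$ be the modular group, $D(\psi\|\chi)$ the relative entropy and $u_t=[\psi:\chi]_t$ the Connes cocycle. For matrices, $u_t=\rho_\psi^{it}\rho_\chi^{-it}$. We need the following results.

**(F1)** [24] The unitaries $u_t$ are strongly continuous in $t$ and satisfy $u_{t+v}=u_t\sigma^\chi_t(u_v)$. Together with $\chi$ they determine $\psi$. The chain rule $[\psi:\chi]_t=[\psi:\chi']_t[\chi':\chi]_t$ holds. If a nonzero projection $p$ is fixed by $\sigma^\chi$, commutes with all $u_t$, and satisfies $\psi(p)=\chi(p)$, then the normalized restrictions to $p\mathcal Mp$ have cocycle $pu_t$.

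**(F2)** [24], [25] If a subalgebra $\mathcal R$ is $\sigma^\chi$-invariant, there is a $\chi$-preserving normal conditional expectation $E$ onto $\mathcal R$, and $\sigma^\chi$ fixes the center of $\mathcal R$. If $\mathcal R$ also contains all $u_t$, then $\psi=\psi\circ E$ and $u$ is the cocycle of the restrictions.

**(F3)** [26] If $D(\psi\|\chi)$ is finite and is unchanged by restriction to a subalgebra, then the cocycle is also unchanged.

**(F4)** [27] Let $\chi_n$ be faithful normal states on algebras $\mathcal M_n$, and take limits along a free ultrafilter. Let $\mathcal I$ be the set of bounded sequences with $\|x_n\|_\sharp^2:=\chi_n(x_n^*x_n+x_nx_n^*)\to0$. The bounded sequences that multiply $\mathcal I$ into itself on both sides form, modulo $\mathcal I$, a von Neumann algebra called the *ultraproduct*. The state $\chi=\lim\chi_n$ is faithful and normal on it, and $\sigma_t^\chi$ acts componentwise.

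Let $K$ be a finite-dimensional Hilbert space, and let $\tau$ denote the normalized trace. Consider a normal state $\varphi$ on $\mathcal B(K)\otimes\mathcal M$, with restriction $\omega$ to $\mathcal M$. We call it *$\kappa$-regular* if $\omega$ is faithful and $\varphi\ge\kappa\,\tau\otimes\omega$. The bound $\varphi\le(\dim K)^2\,\tau\otimes\omega$ always holds.

The *moments* of $\varphi$ are the values of $\omega$ on the words in the matrix entries of $[\varphi:\tau\otimes\omega]_t$, $t\in\mathbb Q$, and their adjoints. They have modulus at most one. For a channel $\Lambda:K\to X$, define
$$H_\Lambda(\varphi)=\log\dim X-D(\Lambda\varphi\,\|\,\tau\otimes\omega).$$
For matrices this is the conditional entropy of $X$.

**Lemma 3 (Limits).**

1. *If $c\chi_n\le\psi_n\le\chi_n/c$ for a fixed $c>0$, then $[\psi:\chi]_t$ is represented by $([\psi_n:\chi_n]_t)_n$, and $D(\psi_n\|\chi_n)\to D(\psi\|\chi)$.*
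2. *If the states $\varphi_n$ are $\kappa$-regular, so is their ultraproduct $\varphi$. Their moments and their values of $H_\Lambda$ converge to those of $\varphi$.*
3. *If projections $p_n$ represent $p\neq0$, then the ultraproduct of the algebras $p_n\mathcal M_np_n$, with the normalized restricted states, is $p\mathcal Mp$.*

*Proof.* (1) Comparable sequences of states define the same $\mathcal I$, and ultraproducts commute with tensoring by a matrix algebra. Apply (F4) to the states $x\mapsto\frac12(\psi_n(x_{11})+\chi_n(x_{22}))$ on $2\times2$ matrices over $\mathcal M_n$. Their modular groups send $e_{12}$ to $e_{12}\otimes[\psi_n:\chi_n]_t$, which proves the first claim.

Let $\ell_n$ be a real random variable distributed as the logarithm of the relative modular operator $\Delta_{\chi_n,\psi_n}$ in the vector state of $\psi_n$. Then
$$D(\psi_n\|\chi_n)=-\mathbb E\ell_n,\qquad\mathbb Ee^{it\ell_n}=\psi_n([\chi_n:\psi_n]_t),\qquad\mathbb Ee^{\pm\ell_n}\le1/c.$$
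The characteristic functions converge and the variables are uniformly integrable, so the means converge.

(2) Regularity passes to the limit, and the moments converge by (1). So does $H_{\Lambda'}$ for $\Lambda'=(1-\delta)\Lambda+\delta\tau$. Convexity and Donald's identity [25] give $|H_{\Lambda'}-H_\Lambda|\le2\delta\log\dim X+h(\delta)$ on every algebra. Let $\delta\to0$.

(3) Let $\mathcal I'$ consist of the sequences of $\mathcal I$ that lie in the corners. A multiplier of $\mathcal I$ that lies in the corners multiplies $\mathcal I'$. Conversely, let $x$ be a multiplier of $\mathcal I'$ and let $y\in\mathcal I$. The sequence $(p_ny_ny_n^*p_n)^{1/2}$ lies in $\mathcal I'$, so $\chi_n(x_ny_ny_n^*x_n^*)\to0$. Also $\chi_n(y_n^*x_n^*x_ny_n)\le\|x\|^2\chi_n(y_n^*y_n)\to0$. Thus $xy\in\mathcal I$. The same argument for the adjoints gives $yx\in\mathcal I$. ∎

**Lemma 4 (Finitely many moments determine the entropy).** *Given $\kappa,\Lambda$ and $\delta>0$, there are $\eta>0$ and a finite set of words with the following property. If the moments of two $\kappa$-regular states differ by at most $\eta$ on these words, then their values of $H_\Lambda$ differ by at most $\delta$.*

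*Proof.* Otherwise Lemma 3(2) yields two $\kappa$-regular states with equal moments and different values of $H_\Lambda$. For either state, let $\mathcal R$ be the algebra generated by the entries of its cocycle. It is invariant under the modular group, since $\sigma_t(u_v)=u_t^*u_{t+v}$. By (F2), both $\Lambda\varphi$ and $\tau\otimes\omega$ are preserved by the expectation onto $\mathcal B(X)\otimes\mathcal R$. So $H_\Lambda$ can be computed on $\mathcal R$.

Equal moments give an isomorphism between the two algebras $\mathcal R$ that preserves $\omega$ and the cocycle. By (F1) it also preserves $\varphi$, and hence $H_\Lambda$. This is a contradiction. ∎

## Appendix B. Proof of Lemma 1

*Compactness.* Depolarizing both legs with weight $\kappa$ changes $B_a$ by an amount that is uniformly small with $\kappa$. After restricting each side system to its support, the two states are then $\kappa$-regular and their product is $\kappa^2$-regular. Each moment of the product is a moment of $\mu$ times a moment of $\nu$. By Lemma 4, finitely many moments of $\mu$ determine $B_a(\mu,\cdot)$ to any given accuracy. These functions therefore form a totally bounded set. The argument does not use the constraint on the marginals.

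*Affinity and continuity.* Conditional entropy is affine under flagged mixtures, so $\mathcal K_a$ is convex. The pairing $B_a$ is evaluation in either variable. It is therefore bilinear and $1$-Lipschitz in each message.

Let $\nu_j$ be the message on leg $j$. The chain rule gives
$$V_\xi=B_a(T_{\xi,j},\nu_j)+V_{\xi\setminus j},\tag{8}$$
where $\xi\setminus j$ is the source with leg $j$ traced out. Neither $T_{\xi,j}$ nor $V_{\xi\setminus j}$ depends on $\nu_j$. Hence $V_\xi$ is affine and $1$-Lipschitz in $\nu_j$, and summing the derivatives over the legs gives (4).

By (8), the value of $T_{\xi,j}$ on a test message is $V_\xi-V_{\xi\setminus j}$. Apply (8) at another leg $l$ to each of these two terms. As a function of $\nu_l$, this value is then a constant plus a difference of two evaluations of $\nu_l$. So $T_{\xi,j}$ is affine in $\nu_l$, with a linear part of norm at most $2$. It is continuous in $\xi$ by [23], so its average is defined and lies in $\mathcal K_a$.

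*Order.* Take the closed convex cone generated by the differences $\mu'-\mu$, where $\mu$ is obtained from $\mu'$ by a channel on the side system. Every message can be obtained from $\top$ and can be reduced to $\bot$. When the other messages are finite-dimensional, the linear part of $T_{\xi,j}$ maps generators to generators, and so it preserves the cone. By continuity this holds for all messages, which proves (1).

For two generators $x,y$, Stinespring's theorem lets us assume that the channels are partial traces $AZ\to A$ and $A'Z'\to A'$. Then
$$B_a(x,y)=-I(Z:Z'|XAA')\le0.$$
Passing to the closed cone one variable at a time proves (3).

Finally, data processing and (3) give $x(\top)\le x(\nu)\le0$ for $x$ in the cone. So $\|x\|=-x(\top)$ on the cone of each type. This proves (2) and the antisymmetry of the order. ∎

## Appendix C. Concentration of the entropy

Here the operations may be channels on one or two legs from any fixed finite list. The constants depend on this list and on $L$.

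**Lemma 5 (Stability under postselection).** *Let $\rho$ be the observed state of the network. Let $p$ be a projection on the observed system, which may depend on the network and on further randomness. Put $z=\operatorname{tr}\rho p$ and $\rho^p=p\rho p/z$. Then*
$$\mathbb E\big[z\,|S(\rho^p)-\mathbb ES(\rho)|\big]\le C\sqrt n\log^2n.$$

*Proof.* Resampling a source or exchanging two legs leaves the state unchanged outside a subsystem of bounded dimension. It therefore changes $S(\rho)$ by at most $C$. The martingale bound for independent variables and uniform permutations gives $\operatorname{Var}S(\rho)\le Cn$. It remains to bound $z|S(\rho^p)-S|$ for a fixed network, where $S=S(\rho)$.

Purify the sources and dilate the operations to unitaries. The global vector $\Psi$ is obtained from a product vector by unitaries on disjoint systems of bounded dimension. So $\Psi$ spans the kernel of a sum $\mathsf H$ of at most $Cn$ commuting projections, each acting on a system of bounded dimension.

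Let $\Pi$ project on the eigenvalues of $\rho$ that are at least $e^{-S-1}$. Its rank is at most $e^{S+1}$. By Markov's inequality, $b=\langle\Psi,\Pi\Psi\rangle\ge1/(S+1)\ge1/(Cn)$. A rescaled Chebyshev polynomial $f$ of degree $g=O(\sqrt n\log n)$ satisfies $f(0)=1$ and $|f|\le b/n$ on $[1,Cn]$. Put $\Psi'=f(\mathsf H)\Pi\Psi/b$. Then $\|\Psi'-\Psi\|\le1/n$. Across the cut between the observed system and the rest, the Schmidt rank of $\Psi'$ is at most
$$\mathsf R=e^{S+1}(g+1)(Cn)^g.$$
The same bound holds for $p\Psi'$. So $\rho^p$ has weight at most $1/(zn^2)$ outside a subspace of dimension at most $\mathsf R$, and
$$S(\rho^p)\le\log2+\log\mathsf R+Cn/(zn^2).$$
Hence $z(S(\rho^p)-S)\le C\sqrt n\log^2n$, and the same holds for $1-p$.

Pinching increases the entropy, so $zS(\rho^p)+(1-z)S(\rho^{1-p})\ge S-\log2$. The upper bound for $1-p$ then gives the lower bound for $p$. ∎

## Appendix D. Proof of Proposition 1

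### A. A criterion for factorization

For each $n$, let $\rho$ be a random state on $K_1\otimes K_2\otimes Y$. The spaces $K_1,K_2$ are fixed, while $Y$ depends on $n$. The state is a function of random data $(G,\iota)$, and its marginal on $K_2Y$ depends only on $G$. For a projection $p=p_n(G)$ on $Y$, let $\mathbb E^p$ be the expectation weighted by $\operatorname{tr}\rho p$ and normalized.

**Lemma 6 (Factorization).** *Assume the following.*

*(a) $\mathbb E\,I(K_1:K_2|Y)\to0$.*

*(b) For every channel $\Lambda:K_1\to X$ and all projections $p_n(G)$ with $\liminf\mathbb E\operatorname{tr}\rho p>0$,*
$$\liminf_n\big(\mathbb E^pS(X|Y)_{\Lambda\rho^p}-\mathbb E\,S(X|Y)_{\Lambda\rho}\big)\ge0.$$

*Let $\rho'$ be an independent copy of $\rho$. Then, for every channel $\mathsf N:K_1K_2\to X$,*
$$\mathbb E\,S(X|Y)_{\mathsf N\rho}-\mathbb E\,S(X|YY')_{\mathsf N(\rho_{K_1Y}\otimes\rho'_{K_2Y'})}\to0.$$

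*Proof.* It suffices to prove convergence along every free ultrafilter. Depolarize $K_1$ and $K_2$ with weight $\kappa$. This preserves (a) and (b), and by [23] it is enough to treat each fixed $\kappa>0$.

Let $\mathcal M_n$ be the algebra of bounded functions of $(G,\iota)$ whose values are operators on the support of $\rho_Y$. The functional $\varphi_n=\mathbb E\operatorname{tr}(\rho\,\cdot)$ is a $\kappa^2$-regular state on $\mathcal B(K_1K_2)\otimes\mathcal M_n$. Its marginals $\varphi_n^1,\varphi_n^2$ are $\kappa$-regular. We must show that $H_{\mathsf N}(\varphi_n)-H_{\mathsf N}(\varphi_n^1\otimes\varphi_n^2)\to0$.

Let $\varphi,\varphi^1,\varphi^2$ be the ultraproduct states, with restriction $\omega$ to $\mathcal M$. Let $u,u^1,u^2$ be their cocycles, and $\sigma$ the modular group of $\omega$.

*Step 1: commuting algebras.* By (a) and Lemma 3(1),
$$D(\varphi\,\|\,\tau\otimes\varphi^2)=D(\varphi^1\|\tau\otimes\omega).$$
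By (F3), $[\varphi:\tau\otimes\varphi^2]_t=u_t^1$. The chain rule then gives $u_t=u_t^1u_t^2$. Writing the cocycle identity for $u_{t+v}$ in two ways yields
$$u_t^1\,\sigma_t(u_v^1)\,u_t^2\,\sigma_t(u_v^2)=u_t^1\,u_t^2\,\sigma_t(u_v^1)\,\sigma_t(u_v^2).$$
So $u_t^2$ commutes with $\sigma_t(u_v^1)=(u_t^1)^*u_{t+v}^1$ for every $v$. The choice $v=-t$ shows that it commutes with $u_t^1$, and hence with every $u_v^1$.

The two cocycles act on different matrix factors. Their entries therefore generate commuting algebras $\mathcal R_1,\mathcal R_2\subseteq\mathcal M$. Both are $\sigma$-invariant.

*Step 2: the remaining correlation is classical.* Fix $\delta>0$, and take $\eta$ and the finite set of words given by Lemma 4 for $\kappa^2$, $\mathsf N$ and $\delta$. Each word in the entries of $u$ has the form $xy$, where $x$ is a word in the entries of $u^1$ and $y$ is a word in those of $u^2$.

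Let $E$ be the $\omega$-preserving expectation onto $\mathcal R_2$. Since $x$ commutes with $\mathcal R_2$, the element $E(x)$ is central in $\mathcal R_2$. Choose a finite partition of unity into nonzero central projections $p_k$ of $\mathcal R_2$, such that each relevant $E(x)$ is within $\eta/4$ of a constant on each $p_k$. Put $\pi_k=\omega(p_k)$ and $\omega_k=\omega(p_k\cdot p_k)/\pi_k$. Since $\omega(xy)=\omega(E(x)y)$,
$$\Big|\omega(xy)-\sum_k\pi_k\,\omega_k(x)\,\omega_k(y)\Big|\le\eta/2.\tag{9}$$

*Step 3: return to finite $n$.* Each $p_k$ is a $\|\cdot\|_\sharp$-limit of polynomials in the entries of $u^2$, and these have representatives that depend only on $G$. Conditional expectation given $G$ contracts $\|\cdot\|_\sharp$. Applying it to a self-adjoint representative of $p_k$ therefore gives another representative. Taking its spectral projection on $[\frac12,\infty)$, we get a representative by projections $p_{n,k}(G)$.

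Let $\varphi_{n,k}^i$ be the normalized compression of $\varphi_n^i$ by $p_{n,k}$. It is $\kappa$-regular. The projection $p_k$ is fixed by $\sigma$ and commutes with $u^1$ and $u^2$. By Lemma 3 and (F1), the moments of $\varphi_{n,k}^1$ and $\varphi_{n,k}^2$ converge to the numbers $\omega_k(x)$ and $\omega_k(y)$.

Apply Lemma 4 to $\varphi_n$ and $\bigoplus_k\pi_k\,\varphi_{n,k}^1\otimes\varphi_{n,k}^2$. By (9),
$$\lim_n\Big|H_{\mathsf N}(\varphi_n)-\sum_k\pi_kH_{\mathsf N}(\varphi_{n,k}^1\otimes\varphi_{n,k}^2)\Big|\le\delta.\tag{10}$$
Moreover, $\bigoplus_k\pi_k\varphi_{n,k}^i$ and $\varphi_n^i$ have the same limiting moments. Lemma 4 therefore gives, for every $\Lambda$,
$$\sum_k\pi_kH_\Lambda(\varphi_{n,k}^1)-H_\Lambda(\varphi_n^1)\to0,\tag{11}$$
$$\sum_k\pi_kH_{\mathsf N}(\varphi_n^1\otimes\varphi_{n,k}^2)-H_{\mathsf N}(\varphi_n^1\otimes\varphi_n^2)\to0.\tag{12}$$

*Step 4: removing the correlation.* Set $p_{n,k}=1$ whenever its weight is below $\pi_k/2$. This changes nothing along the ultrafilter, and it makes (b) applicable. Thus $H_\Lambda(\varphi_{n,k}^1)-H_\Lambda(\varphi_n^1)$ has a nonnegative limit for every $k$. By (11), each of these limits is zero.

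Take for $\Lambda$ the channel that prepares a fixed finite-dimensional state $\nu$ on $K_2\otimes A$ and applies $\mathsf N$. We obtain
$$H_{\mathsf N}(\varphi_{n,k}^1\otimes\nu)-H_{\mathsf N}(\varphi_n^1\otimes\nu)\to0.$$
By the total boundedness proved in Appendix B, this convergence is uniform in $\nu$. The state $\varphi_{n,k}^2$ is a classical average of finite-dimensional states, so it may be substituted for $\nu$. Combining this with (10) and (12), we get
$$\lim_n|H_{\mathsf N}(\varphi_n)-H_{\mathsf N}(\varphi_n^1\otimes\varphi_n^2)|\le\delta.$$
Since $\delta$ is arbitrary, the lemma follows. ∎

### B. Verification of the criterion

Fix any sequence of admissible loads. Call a *round* a set of uniformly chosen free legs, one from each class. Let $\gamma_n(j)$ be the change of $F$ when the number of pins per class goes from $j$ to $j+1$. Then $|\gamma_n|\le C$.

Let $Y$ be the observed system with $j$ pins per class, and let $Z_1,Z_2,\dots$ be further disjoint rounds. By exchangeability,
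$$\gamma_n(j)-\gamma_n(j+g)=\mathbb E\,I(Z_{g+1}:Z_1\cdots Z_g|Y)\ge0.\tag{13}$$
By Helly's theorem, every subsequence has a further subsequence along which $\gamma_n(\lfloor un\rfloor)$ converges to a monotone function on $(0,2\epsilon)$. By dominated convergence, it suffices to show that the integrand of Proposition 1 tends to zero at each continuity point $u<\epsilon$ of this function. Fix such a point and put $j=\lfloor un\rfloor$. Then
$$\lim_{\eta\to0}\limsup_n\big(\gamma_n(j)-\gamma_n(j+\lceil\eta n\rceil)\big)=0.\tag{14}$$

For fixed $g$, the chain rule and (14) give
$$\mathbb E\,I(Z_1\cdots Z_g:Z_{g+1}\cdots Z_{2g}|Y)\le g\big(\gamma_n(j)-\gamma_n(j+2g)\big)\to0.$$
By data processing, any two disjoint bounded samples of free legs have vanishing expected conditional mutual information. The increment due to $\alpha$ is therefore the sum of the increments due to its operations separately, up to $o(1)$. For a probe, this increment is exactly $\beta_e$.

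For an edge, let $K_1$ and $K_2$ be its two legs, which belong to different classes. Let $G$ consist of the network and the choice of $K_2$, and let $\iota$ be the choice of $K_1$. We have just verified hypothesis (a) of Lemma 6.

To verify (b), apply $\Lambda$ to $M=\lceil\eta n\rceil$ distinct uniform free legs in the class of $K_1$, and call the outputs $X_1,\dots,X_M$. Then
$$\begin{aligned}M\,\mathbb E^pS(X_1|Y)_{\rho^p}&\ge\mathbb E^pS(X_1\cdots X_M|Y)_{\rho^p}\\&=\mathbb E\,S(X_1\cdots X_M|Y)_\rho+o(n)\\&\ge M\big(\mathbb E\,S(X_1|Y)_\rho-\gamma_n(j)+\gamma_n(j+M)\big)+o(n).\end{aligned}$$
The first line uses strong subadditivity and the exchangeability of these legs given $G$. The second line is Lemma 5, applied to the networks with and without the $M$ new operations. The third line follows from the chain rule, data processing and (13). Dividing by $M$, then letting $n\to\infty$ and $\eta\to0$, we obtain (b) from (14).

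By Lemma 6, the increment due to the edge is asymptotically the same as if its two legs came from independent copies of the network. That quantity is $B_a(Q_{i,a},Q_{i',\bar a})=\beta_e$. ∎
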